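\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\UU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

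\title[A kinetic spray model with gyroscopic effects]{Mean-field limit for a spray model with gyroscopic effects beyond the monokinetic regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Euler--Vlasov spray model of Moussa and Sueur from the dynamics of $N$ solid particles in a planar perfect fluid, with the exact Biot--Savart interaction. Ménard proved this limit in the monokinetic regime.

We first remove the monokinetic assumption, for independent random data in which the vorticity of the fluid is carried by $N$ very small patches. The convergence holds on every bounded time interval, without cutoff or noise, at the rate $N^{-1/2}$ up to a power of $\ln N$. We then return to deterministic monokinetic data, extend Ménard's theorem to vorticities that are only bounded, and lower its error term to $N^{-1}\ln N$.
\end{abstract}

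\maketitle

\section{Introduction}

This paper concerns the microscopic origin of the spray model of Moussa and Sueur \cite{MS}, in which a planar perfect fluid carries a cloud of solid particles subject to a lift force. Let $u^\bot:=(-u_2,u_1)$ and
\[
g(x):=-\frac1{2\pi}\ln|x|,\qquad K(x):=-\nabla g(x)=\frac{x}{2\pi|x|^2}.
\]
The vorticity $\omega(t,x)$ and the density of particles $f(t,x,\xi)$ solve
\begin{equation}\label{kin}
\left\{\begin{aligned}
&\partial_t\omega+\div(\omega V)=0\\
&\partial_tf+\xi\cdot\nabla_xf+(\xi^\bot+E)\cdot\nabla_\xi f=0\\
&E=K\ast(\omega+\rho),\qquad V=E^\bot,\qquad \rho=\textstyle\int f\dd\xi .
\end{aligned}\right.
\end{equation}
The force $\xi^\bot+E$ equals $(\xi-V)^\bot$. The corresponding microscopic model, which comes from the work of Glass, Lacave and Sueur \cite{GLS}, is
\begin{equation}\label{micro}
\left\{\begin{aligned}
&\partial_t\omega_N+\div(\omega_NV_N)=0\\
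&\dot q_i=p_i,\qquad \dot p_i=p_i^\bot+K\ast\omega_N(q_i)+\frac1N\sum_{j\neq i}K(q_i-q_j)\\
&V_N=\big(K\ast(\omega_N+\rho_N)\big)^\bot,\qquad \rho_N=\frac1N\sum_{i=1}^N\delta_{q_i}.
\end{aligned}\right.
\end{equation}
We consider initial data such that
\begin{equation}\label{data}
\omega_N^0\in L^\infty\text{ has compact support, and the }q_i^0\text{ are distinct and lie outside }\supp\omega_N^0 .
\end{equation}
Lacave and Miot \cite{LM} proved that \eqref{micro} then has a unique global weak solution, that the particles never collide, and that $\omega_N$ is transported by the area-preserving flow of $V_N$.

In \cite{MS}, Moussa and Sueur obtained \eqref{kin} as the limit of \eqref{micro} after replacing $K$ by a Lipschitz kernel.

In \cite{Men}, Ménard treated the true kernel when $f=\rho\,\delta_{\xi=v(t,x)}$. In this case \eqref{kin} becomes
\begin{equation}\label{mono}
\partial_t\omega+\div(\omega V)=0,\qquad \partial_t\rho+\div(\rho v)=0,\qquad \partial_tv+(v\cdot\nabla)v=v^\bot+E .
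\end{equation}
His theorem assumes that $\omega$ is Lipschitz and that $\omega_N^0$ is close to $\omega_0$ in $L^2\cap\dot H^{-1}$. Its proof uses the modulated energy of Duerinckx and Serfaty \cite{Ser}, which is specific to monokinetic limits. For point vortices alone, Rosenzweig \cite{Ros} extended that method to bounded vorticities.

Outside the monokinetic regime, the results we know of for singular forces concern Newtonian particles without a fluid. Hauray and Jabin \cite{HJ} treated forces of size $|x|^{-s}$ with $s<1$, and Bresch, Duerinckx and Jabin \cite{BDJ} treated forces in $L^2_{\rm loc}$. Feistl-Held and Pickl \cite{FP} reached the planar Coulomb force with a cutoff at scale $N^{-2}$.

Recently Duerinckx and Jabin \cite{DJ} derived the planar Vlasov--Poisson equation without cutoff, by duality and velocity averaging. They obtain the narrow convergence of the marginals, without a rate, and the law of the fluctuations at finitely many times. Nam and Nguyen \cite{NN} allow stronger singularities in the presence of a vanishing noise. These theorems do not apply to \eqref{micro}. The fluid obeys a first order equation, and a solid particle traps the fluid lying within a distance of order $1/N$.

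\subsection{Main results}

We write $\langle z\rangle:=(1+|z|^2)^{1/2}$ and fix an exponent $a\geq1$.

\begin{definition}\label{regular}
A probability density $\mu$ on $\R^2$ or $\R^4$ is called regular if it is positive, of class $\mathcal C^2$, and if for some $c,C>0$,
\[
\mu(z)\leq Ce^{-c|z|^a},\qquad |\nabla\ln\mu(z)|+|\nabla^2\ln\mu(z)|\leq C\langle z\rangle^{a-1}.
\]
\end{definition}

Gaussian densities are regular with $a=2$. We check in Proposition \ref{wp} that regular data generate a global solution of \eqref{kin}. Our main result is the following.

\begin{theorem}\label{main}
Let $f_0,\omega_0$ be regular, let $(f,\omega)$ be the associated solution of \eqref{kin}, and let $T>0$. There exist $c,C>0$ such that the following holds whenever
\[
N\geq C,\qquad \ln N\leq\lambda\leq N^c,\qquad 0<\epsilon\leq e^{-N^7}.
\]
Draw $(q_i^0,p_i^0)_{i\leq N}$ with law $f_0$ and $(y_j)_{j\leq N}$ with law $\omega_0$, all independently, and set
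\[
\omega_N^0:=\frac1{N\pi\epsilon^2}\sum_{j=1}^N\one_{B(y_j,\epsilon)} .
\]
On an event of probability at least $1-C/\lambda$, condition \eqref{data} holds and the solution of \eqref{micro} satisfies
\begin{gather}
\sup_{t\leq T}\bigg(\Big\|\frac1N\sum_{i=1}^N\delta_{(q_i(t),p_i(t))}-f(t)\Big\|_{H^{-5}}+\norm{\omega_N(t)-\omega(t)}_{H^{-5}}\bigg)\leq\frac{\lambda^C}{\sqrt N},\label{conv}\\
\frac1N\sum_{i=1}^N\sup_{t\leq T}\big|(q_i,p_i)(t)-\bar z_i(t)\big|\leq\frac{\lambda^C}{\sqrt N},\label{traj}
\end{gather}
where $\bar z_i$ is the characteristic of \eqref{kin} starting from $(q_i^0,p_i^0)$.
\end{theorem}

The choice $\lambda=\ln N$ gives the rate $N^{-1/2}(\ln N)^C$. By the central limit theorem at $t=0$, the exponent $1/2$ in \eqref{conv} cannot be improved.

The proof goes through the system in which each patch is reduced to a point. We call an index $k\leq N$ \emph{solid} and set $z_k=(x_k,\xi_k)\in\R^4$. We call an index $N<k\leq2N$ \emph{fluid} and set $z_k=x_k\in\R^2$. With $E_k:=\frac1N\sum_{l\neq k}K(x_k-x_l)$, the configuration $Z=(z_1,\dots,z_{2N})$ solves
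\begin{equation}\label{points}
\left\{\begin{aligned}
&\dot x_k=\xi_k,\qquad\dot\xi_k=\xi_k^\bot+E_k&&(k\text{ solid})\\
&\dot x_k=E_k^\bot&&(k\text{ fluid}).
\end{aligned}\right.
\end{equation}
For this system we bound the joint law of all $2N$ points.

\begin{theorem}\label{density}
Let $f,\omega,T$ be as above, let $G(t):=f(t)^{\otimes N}\otimes\omega(t)^{\otimes N}$, and let $Z(0)$ have law $G(0)$. There exist $c,C,\kappa>0$ such that, if $N\geq C$ and $\ln N\leq\lambda\leq N^c$, there is an event $\Omega$ with $\PP(\Omega)\geq1-C/\lambda$ and
\begin{equation}\label{dom}
\E\big[\one_\Omega\,Y(Z(t))\big]\leq\lambda^\kappa\int Y\,G(t)\dd Z\qquad\text{for all }t\leq T\text{ and all measurable }Y\geq0 .
\end{equation}
Moreover, for $n\leq N$ and $t\leq T$, the law $F_{N,n}(t)$ of $n$ solid and $n$ fluid points satisfies
\begin{equation}\label{tv}
\norm{F_{N,n}(t)-f(t)^{\otimes n}\otimes\omega(t)^{\otimes n}}_{L^1}\leq C\bigg(N^{-c}+\sqrt{\frac{n\ln N}N}\bigg).
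\end{equation}
\end{theorem}

\begin{remark}
The vorticities $\omega_N^0$ of Theorem \ref{main} are not bounded uniformly in $N$. We use their concentration to gain access to Liouville's theorem for \eqref{points}. We do not prove the kinetic limit for uniformly bounded vorticities, and to our knowledge it remains open.
\end{remark}

For uniformly bounded vorticities we have a deterministic monokinetic result, which contains the mean-field theorem of \cite{Men}. Let $\Delta$ be the diagonal of $\R^2\times\R^2$ and
\begin{align*}
\mathcal F_N&:=\iint_{\Delta^c}g(x-y)\,(\rho_N-\rho)^{\otimes2}(\mathrm dx\dd y),\\
\mathcal G_N&:=\frac1N\sum_{i=1}^N|p_i-v(q_i)|^2+\mathcal F_N+\norm{K\ast(\omega_N-\omega)}_{L^2}^2+B\frac{\ln N}N .
\end{align*}
The constant $B$, fixed in \eqref{coer}, depends only on $\norm\rho_{L^\infty}$ and makes $\mathcal G_N$ positive.

\begin{theorem}\label{monothm}
Let $(\rho,\omega,v)$ be a weak solution of \eqref{mono} on $[0,T]$ with $v\in W^{1,\infty}([0,T]\times\R^2)$. Assume that $\rho\geq0$ and $\omega$ are bounded, compactly supported, weakly continuous in time and of integral one. Consider solutions of \eqref{micro} satisfying \eqref{data}, with $\int\omega_N^0=1$ and $\sup_N\norm{\omega_N^0}_{L^1\cap L^\infty}<\infty$. There is $C>0$ such that for $N\geq C$ and $t\leq T$:
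\begin{enumerate}
\item $\mathcal G_N(t)\leq C\max\big(\mathcal G_N(0),\,\mathcal G_N(0)^{\exp(-Ct)}\big)$.
\item If $\nabla V\in L^\infty$, then $\mathcal G_N(t)\leq C\mathcal G_N(0)$.
\item If $\nabla\omega\in L^\infty$, then $\mathcal G_N':=\mathcal G_N+\norm{\omega_N-\omega}_{L^2}^2$ satisfies $\mathcal G'_N(t)\leq C\mathcal G'_N(0)$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{compare}
Assuming that $\nabla\omega$ is bounded and $\nabla v$ is continuous, Ménard proves $\mathcal H_N(t)\leq C(\mathcal H_N(0)+N^{-\beta})$ for his modulated energy $\mathcal H_N$ and some $\beta>0$. Point (3) gives this estimate with $N^{-1}\ln N$ in place of $N^{-\beta}$, as we check at the end of Section \ref{sec:mono}. Point (1) needs neither a derivative of $\omega$ nor strong convergence of the vorticities.
\end{remark}

To prove Theorem \ref{density} we follow the likelihood ratio between the law of $Z(t)$ and $G(t)$. Its logarithmic derivative is the sum over pairs that appears in the relative entropy method of Jabin and Wang \cite{JW1,JW2}, and we use their cancellations and their symmetrization. Deducing a density bound from exponential integrability of this derivative goes back to Cruzeiro \cite{Cru}. Correcting the density beforehand is an idea from the theory of quasi-invariant measures \cite{Tzv,OT}. The gain that relative motion brings to singular forces is used in other forms in \cite{HJ,DJ,NN}. Our contribution is a pair of explicit correctors, one for passing pairs and one for trapped pairs, and the estimates that make this scheme work for \eqref{points}.

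Section \ref{sec:wp} constructs the solutions of \eqref{kin} and \eqref{points}. Section \ref{sec:kin} proves Theorems \ref{density} and \ref{main}. Section \ref{sec:mono} proves Theorem \ref{monothm} and can be read on its own.

\section{Global Well-Posedness}\label{sec:wp}

From now on $N$ is large. The constants $c,C$ may change from line to line and depend on $T$ and on the limit solution, but never on $N$, $t$, $\lambda$, $\epsilon$ or the parameter $S$ introduced below. We will use the classical bound
\begin{equation}\label{pot}
\norm{\,|K|\ast|h|\,}_{L^\infty}\leq C\norm h_{L^1}^{1/2}\norm h_{L^\infty}^{1/2}.
\end{equation}

\begin{proposition}\label{wp}
If $f_0,\omega_0$ are regular, then \eqref{kin} has a classical solution on every interval $[0,T]$ such that $f(t)$ and $\omega(t)$ are regular with uniform constants, and $E,\nabla E,\nabla^2E,\partial_tE$ are bounded and continuous.
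\end{proposition}

\begin{proof}
If $K$ is mollified, the system has a global solution given by characteristics \cite{MS}. We prove bounds that do not depend on the mollification.

Let $I(t):=\int_0^t\norm E_{L^\infty}$. Since $\xi\cdot\xi^\bot=0$, the speed $|\xi|$ varies by at most $I(t)$ along a characteristic. Hence $\norm{\rho(t)}_{L^\infty}\leq C(1+I(t))^2$, and \eqref{pot} gives $I'\leq C(1+I)$. So $E$, $\rho$ and $\omega$ are bounded, and $E$ is log-Lipschitz.

Write $\mu(t)=\mu_0\circ\Phi_t$, where $\mu$ is $f$ or $\omega$ and $\Phi_t$ is the backward flow. We have $c\langle z\rangle\leq\langle\Phi_t(z)\rangle\leq C\langle z\rangle$, and for some $\gamma\in(0,1)$ we have $|\Phi_t(z)-\Phi_t(z')|\leq C|z-z'|^\gamma$ when $|z-z'|\leq1$. The derivatives of $\mu_0$ of order at most two are $O(e^{-c|z|^a})$. Thus $\omega+\rho$ is bounded in $\mathcal C^{0,\gamma}$, and $E$ is bounded in $\mathcal C^{1,\gamma}$ by Schauder's estimates. In turn $\nabla\Phi_t$ is bounded in $\mathcal C^{0,\gamma}$, $\omega+\rho$ in $\mathcal C^{1,\gamma}$, $E$ in $\mathcal C^{2,\gamma}$, and $\nabla^2\Phi_t$ in $L^\infty$. The chain rule gives the bounds of Definition \ref{regular}.

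Finally $\partial_tE=-K\ast\div(\omega V+\int\xi f\dd\xi)$, where the divergence is continuous and $O(e^{-c|x|^a})$. By Ascoli's theorem, a subsequence of the fields converges locally uniformly together with two space derivatives. The flows then converge, and the limit has the stated properties.
\end{proof}

The proof of Theorem \ref{main} applies to any solution with these properties, so this solution is unique.

\begin{lemma}\label{flow}
System \eqref{points} defines a global flow on the set of configurations with distinct positions, and this flow preserves Lebesgue measure.
\end{lemma}

\begin{proof}
The vector field is smooth and divergence-free on this set. Using $\sum_kx_k^\bot\cdot E_k=0$, one checks that
\[
\frac12\sum_{k\leq N}|\xi_k|^2+\frac1N\sum_{k<l}g(x_k-x_l)\qquad\text{and}\qquad\frac12\sum_{k\leq 2N}|x_k|^2-\sum_{k\leq N}x_k^\bot\cdot\xi_k
\]
are conserved. Along a given trajectory, the second quantity bounds $\sum|x_k|^2$ by a multiple of $1+\sum|\xi_k|^2$, and the first bounds $\sum|\xi_k|^2$ by a multiple of $\ln(2+\sum|x_k|^2)$. So the trajectory is bounded. The first quantity then bounds the mutual distances from below.
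\end{proof}

\section{Mean-field limit in the kinetic regime}\label{sec:kin}

For $k$ solid, set $\mu_k:=f$, $\bar\mu_k:=\rho$ and $D_k:=\nabla_{\xi_k}$. For $k$ fluid, set $\mu_k=\bar\mu_k:=\omega$ and $D_k:=-\nabla^\bot_{x_k}$. The derivatives along the characteristics of \eqref{kin} and along \eqref{points} are respectively
\[
\LL^0:=\partial_t+\sum_{k\leq N}(\xi_k\cdot\nabla_{x_k}+\xi_k^\bot\cdot\nabla_{\xi_k})+\sum_kE(t,x_k)\cdot D_k,\qquad
\LL:=\LL^0+\sum_ke_k\cdot D_k,
\]
where $e_k:=E_k-E(t,x_k)$. We also write
\[
A_k:=-D_k\ln\mu_k(t,z_k),\quad m_k:=\langle z_k\rangle,\quad x_{kl}:=x_k-x_l,\quad A_{kl}:=A_k-A_l,\quad m_{kl}:=m_k+m_l .
\]
Proposition \ref{wp} and the equation $\LL^0\ln\mu_k=0$ give
\begin{equation}\label{A}
|A_k|+|\nabla A_k|\leq Cm_k^{a-1},\qquad|\LL^0A_k|\leq Cm_k^a .
\end{equation}
We denote by $\PP_t$, $\E_t$ and $\norm\cdot_p$ the probability, the expectation and the $L^p$ norm associated with the product density $G(t)$. Since $\LL^0G=0$, we have
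\[
U:=-\LL\ln G=\sum_kA_k\cdot e_k .
\]
The central estimate says that $U$ has an exponential tail up to the time derivative of a bounded function.

\begin{proposition}\label{key}
There is $C_0>0$ such that, for $\ln\ln N\leq S\leq\frac1{20}\ln N$, one can find a $\mathcal C^1$ function $\Theta_S(t,Z)$ with $|\Theta_S|\leq2$ and
\[
\E_t\big(|U-\LL\Theta_S|-C_0S\big)_+\leq C_0e^{-S}\qquad\text{for all }t\in[0,T].
\]
\end{proposition}

\subsection{Proof of Theorem \ref{density}}

We admit Proposition \ref{key} for the moment. Let
\[
R(t):=\ln G(0,Z(0))-\ln G(t,Z(t))=\int_0^tU(s,Z(s))\dd s .
\]
By Lemma \ref{flow}, $\E[e^{-R(t)}Y(Z(t))]=\E_tY$ for $Y\geq0$. Hence for every $M$,
\begin{equation}\label{change}
\E\big[\one_{R(t)\leq M}Y(Z(t))\big]\leq e^M\E_tY .
\end{equation}
Let $j_0:=\lceil8C_0T\rceil$, $t_j:=jT/j_0$ and $c:=2^{-j_0-1}/20$. Define
\[
\Omega_j:=\{R(t)\leq2^j\ln\lambda\text{ for all }t\leq t_j\},
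\]
so that $\PP(\Omega_0)=1$. Fix $j<j_0$, apply Proposition \ref{key} with $S:=2^{j+2}\ln\lambda$, and set $Y:=(|U-\LL\Theta_S|-C_0S)_+$. On $\Omega_j\setminus\Omega_{j+1}$, the first time $\tau$ at which $R=S/2$ belongs to $(t_j,t_{j+1}]$, and
\[
\frac S4\leq R(\tau)-R(t_j)\leq4+\frac S8+\int_{t_j}^{t_{j+1}}\one_{R(t)\leq S/2}\,Y(t,Z(t))\dd t .
\]
As $S\geq40$ for large $N$, the integral is at least one on this event. By \eqref{change}, its expectation is at most $C_0Te^{-S/2}\leq C/\lambda$. Summing over $j$, we find that $\Omega:=\Omega_{j_0}$ has probability at least $1-C/\lambda$. Now \eqref{change} gives \eqref{dom} with $\kappa=2^{j_0}$.

For \eqref{tv}, take $\lambda=N^c$. The law of $Z(t)$ conditioned on $\Omega$ is symmetric within each species and bounded by $2\lambda^\kappa G(t)$. Its entropy relative to $G(t)$ is therefore at most $C\ln N$. By superadditivity of the entropy relative to a product measure, its marginal on $n$ points of each species has relative entropy at most $C\ln N/\lfloor N/n\rfloor$. We conclude by Pinsker's inequality, since removing the conditioning costs at most $2\PP(\Omega^c)$. \qed

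\subsection{Estimates on sums over pairs}

Fix $S$ as in Proposition \ref{key} and set
\begin{equation}\label{param}
\theta:=e^{-S},\qquad r:=\theta^5,\qquad\text{so that}\qquad\ln N\leq\theta^{-1},\qquad r\geq N^{-1/4}.
\end{equation}
We call a function $Y(t,Z)$ \emph{negligible} if $\norm Y_1\leq C\theta$, and \emph{admissible} if $\E_t(|Y|-CS)_+\leq C\theta$, in both cases uniformly in $t$. Negligible functions are admissible. So is any function bounded in absolute value by a constant times a sum of a fixed number of admissible functions.

Let $P_k$ denote integration in $z_k$ against $\mu_k(t)$. For each $n$, the spatial marginal of $m_k^n\mu_k$ is bounded in $L^1\cap L^\infty$. Hence, for $u\geq0$,
\begin{equation}\label{basic}
P_l\big[m_{kl}^nu(x_{kl})\big]\leq C_nm_k^n\norm u_{L^1+L^\infty},\qquad\E_t\big[e^{cm_{kl}^a}u(x_{kl})\big]\leq C\norm u_{L^1+L^\infty},
\end{equation}
where the second bound holds for small $c$, for the same reason. We use \eqref{basic} constantly below.

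Given a family of functions $h_{kl}=h_{lk}$ of $(t,z_k,z_l)$, we define
\[
\UU[h]:=\frac1N\sum_{k<l}(1-P_k)(1-P_l)h_{kl}.
\]
The terms of this sum are orthogonal, and we have
\begin{equation}\label{orth}
\norm{\UU[h]}_2\leq C\max\norm{h_{kl}}_2,\qquad\norm{\UU[h]}_1\leq CN\max\norm{h_{kl}}_1 .
\end{equation}

We recall the inequality of Giné, Latała and Zinn \cite[Theorem 3.3]{GLZ}, in the undecoupled form that follows from \cite{dPM}. Let the $z_k$ be independent, and let $H_{kl}=H_{lk}$ be bounded functions of $(z_k,z_l)$ with $P_kH_{kl}=P_lH_{kl}=0$. Then, with a universal constant $C$, for all $s>0$,
\begin{equation}\label{glz}
\PP\bigg(\Big|\sum_{k<l}H_{kl}\Big|>C\big(\mathsf As^2+\mathsf Bs^{3/2}+\mathsf Cs^{1/2}+\mathsf Ds\big)\bigg)\leq Ce^{-s}.
\end{equation}
Here $\mathsf A=\max\norm{H_{kl}}_\infty$, $\mathsf B^2=\max_k\norm{\sum_{l\neq k}P_lH_{kl}^2}_\infty$, $\mathsf C^2=\sum_{k\neq l}\norm{H_{kl}}_2^2$, and $\mathsf D$ is the supremum of $\sum_{k\neq l}\E[H_{kl}u_k(z_k)v_l(z_l)]$ under the constraints $\sum\norm{u_k}_2^2\leq1$ and $\sum\norm{v_l}_2^2\leq1$.

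\begin{lemma}\label{tail}
\begin{enumerate}
\item If $P_l|h_{kl}|\leq CSm_k^n/N$ for all $k\neq l$ and some fixed $n$, then $\UU[h]-\frac1N\sum_{k<l}h_{kl}$ is admissible.
\item $\UU[h]$ is admissible provided that
\[
|h_{kl}|\leq Cm_{kl}^a\Big(1+\frac1{|x_{kl}|+1/N}\Big)\qquad\text{and}\qquad\norm{h_{kl}}_2^2\leq CS .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The difference in (1) is bounded by $CSN^{-1}\sum_km_k^n$. This has mean $O(S)$ and standard deviation $O(SN^{-1/2})=O(\theta)$, so it is admissible.

We turn to (2). The part of $h$ where $m_{kl}>\ln^2N$ has $L^1$ norm at most $CNe^{-c\ln^2N}$, so its contribution is negligible by \eqref{orth}. We discard it and write $h=h'+h''$ with $h':=h\one_{|h|\leq N/S}$.

Apply \eqref{glz} to $H_{kl}=N^{-1}(1-P_k)(1-P_l)h'_{kl}$. We have
\[
\mathsf A\leq4/S,\qquad\mathsf B^2\leq CN^{-1}(\ln N)^{4a+1},\qquad\mathsf C^2\leq CS .
\]
Since $m_{kl}\leq2m_km_l$, the Cauchy--Schwarz inequality gives
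\[
\E_t|h'_{kl}u_kv_l|\leq C\,\E_t\big[m_l^{2a}(1+|x_{kl}|^{-1})u_k^2\big]^{1/2}\,\E_t\big[m_k^{2a}(1+|x_{kl}|^{-1})v_l^2\big]^{1/2}\leq C\norm{u_k}_2\norm{v_l}_2 .
\]
Applying this to $(1-P_k)u_k$ and $(1-P_l)v_l$, we get $\mathsf D\leq C$. Therefore $\PP_t(|\UU[h']|>Cs^2/S)\leq Ce^{-s}$ for all $s\geq S$. Integrating this bound shows that $\UU[h']$ is admissible.

Where $h''_{kl}\neq0$ we have $|x_{kl}|\leq CSm_{kl}^a/N\leq N^{-3/4}$. It follows that
\begin{equation}\label{big}
|h''_{kl}|\leq Cm_{kl}^{3a}u(x_{kl}),\qquad u(x):=\frac1{|x|}\min\Big(1,\frac{S^2}{N^2|x|^2}\Big),\qquad\norm u_{L^1}\leq\frac{CS}N .
\end{equation}
By (1), it is enough to show that $\frac1N\sum_{k<l}|h''_{kl}|$ is admissible. Consider the graph whose edges are the pairs with $h''_{kl}\neq0$. Given $z_k$ and $z_l$, the probability that a third point lies within $N^{-3/4}$ of $x_k$ or $x_l$ is at most $CN^{-1/2}$. So the edges that meet another edge contribute at most $CSN^{-1/2}$ in expectation, which is negligible.

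The other edges form a matching, that is, a set of disjoint pairs. Let $Y$ be their contribution, and set $\tau_{kl}:=\exp(c|h''_{kl}|/N)-1$. Since $|h''_{kl}|/N\leq Cm_{kl}^a$, estimates \eqref{basic} and \eqref{big} give $\E_t\tau_{kl}\leq CS/N^2$ if $c$ is small. We expand $e^{cY}$ as a product of factors $1+\tau_{kl}$ and use the independence of disjoint pairs:
\[
\E_te^{cY}\leq\sum_{\mathcal M\text{ matching}}\ \prod_{\{k,l\}\in\mathcal M}\E_t\tau_{kl}\leq\prod_{k<l}(1+\E_t\tau_{kl})\leq e^{CS}.
\]
Thus $\E_t(Y-C'S)_+\leq c^{-1}e^{(C-cC')S}\leq C\theta$ for $C'$ large.
\end{proof}

Let $\chi$ be smooth and radial, with $\one_{B(0,1)}\leq\chi\leq\one_{B(0,2)}$. We split $K=K'+K''$ with $K''(x):=\chi(N^3x)K(x)$. Then $K'$ is a smooth gradient, and
\begin{equation}\label{split}
P_l|K'(x_{kl})|^2\leq C\ln N,\qquad\norm{K''}_{L^1}\leq CN^{-3}.
\end{equation}
By the definition of $E$,
\begin{equation}\label{ek}
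e_k=\frac1N\sum_{j\neq k}(1-P_j)K(x_{kj})-\frac1NK\ast\bar\mu_k(x_k).
\end{equation}
Set $e_k^l:=e_k-\frac1NK(x_{kl})$. Given $z_k$, the terms of the sum in \eqref{ek} are independent and centred. So \eqref{split} gives
\begin{equation}\label{field}
\E_t\big[\,|e_k^l|\ \big|\ z_k,z_l\big]\leq C\sqrt{\frac{\ln N}N},\qquad\E_t|e_k|\leq C\sqrt{\frac{\ln N}N}.
\end{equation}

\begin{lemma}\label{Ulem}
Let $\phi_{kl}:=A_{kl}\cdot K(x_{kl})$. Then $U-\UU[\phi]$ is negligible, and for every event $\mathcal A$,
\[
\E_t\big[|U|\one_{\mathcal A}\big]\leq C\sqrt{\PP_t(\mathcal A)\ln N}+C\theta .
\]
\end{lemma}

\begin{proof}
We have $P_k[A_k\cdot K(x_{kl})]=-\int D_k\mu_k\cdot K(x_{kl})\dd z_k=0$, because $K$ is a gradient and does not depend on $\xi_k$. Hence \eqref{ek} gives
\[
U=\UU[\phi]-\frac1N\sum_kA_k\cdot K\ast\bar\mu_k(x_k).
\]
The terms of the last sum are independent, and they are centred by the same identity. So $\norm{U-\UU[\phi]}_2\leq CN^{-1/2}$. For the second assertion, split $K=K'+K''$ in $\phi$ and use \eqref{orth}.
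\end{proof}

\subsection{Proof of Proposition \ref{key}}

Lemma \ref{tail} does not apply to $\phi$, for two reasons. The scales between $1/N$ and $1$ contribute $\ln N$ to the variance, and the singularity is too strong below $1/N$. We remove these two obstacles with two correctors $\Psi_1$ and $\Psi_2$.

Consider a pair $k<l$ with $k$ solid. We call it \emph{solid} if $l$ is solid, and \emph{mixed} otherwise. We write $x=x_{kl}$ and $m=m_{kl}$, and we set
\[
(w,r'):=\begin{cases}\big(\xi_k-\xi_l,\ N^{-2}\big)&\text{for a solid pair},\\ \big(\xi_k-V(t,x_l),\ (rN)^{-1}\big)&\text{for a mixed pair}.\end{cases}
\]
Then $\LL^0x=w$ and $|w|+|\LL^0w|\leq Cm$. We first build an approximate solution of $(w\cdot\nabla_x)J=K$.

Let $\zeta(x):=\chi(x/r)-\chi(x/r')$. Let $\Gamma$ be the radial function with $\nabla\Gamma=\zeta K$ that vanishes for $|x|\geq2r$, so that $|\Gamma|\leq C\ln N$. Let $\alpha\in(-\pi,\pi]$ be the angle from $w$ to $x$. Choose a smooth $2\pi$-periodic function $\sigma$ with $\sigma(\alpha)=\alpha$ for $|\alpha|\leq\pi-\theta$, $|\sigma|\leq\pi$ and $|\sigma'|\leq C/\theta$. Define
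\[
J(x,w):=\frac{1-\chi(w/\theta)}{|w|^2}\Big(\Gamma(x)\,w-\frac1{2\pi}\zeta(x)\sigma(\alpha)\,w^\bot\Big).
\]
This function is smooth and vanishes for $|x|\geq2r$. By \eqref{param},
\begin{equation}\label{J}
|J|\leq C\theta^{-2},\qquad|\nabla_wJ|\leq C\theta^{-3},\qquad|\nabla_xJ|\leq\frac{C\theta^{-2}}{|x|}\one_{|x|\geq r'} .
\end{equation}
Since $w\cdot\nabla_x\alpha=-2\pi K\cdot w^\bot$, we have
\[
(w\cdot\nabla_x)J=\frac{1-\chi(w/\theta)}{|w|^2}\Big(\zeta\,(K\cdot w)w+\zeta\,\sigma'(\alpha)(K\cdot w^\bot)w^\bot-\frac{\sigma(\alpha)}{2\pi}(w\cdot\nabla\zeta)w^\bot\Big).
\]
Now $|K\cdot w^\bot|=|K||w||\sin\alpha|$, the product $\sigma'(\alpha)\sin\alpha$ is bounded, and $|\nabla\zeta|\leq C/|x|$. Therefore
\begin{equation}\label{rem}
|K-(w\cdot\nabla_x)J|\leq\frac C{|x|}\big(\one_{|x|\leq2r'}+\one_{|x|\geq r}+\one_{\mathcal R}\big),\qquad\mathcal R:=\{|w|\leq2\theta\}\cup\{|\alpha|\geq\pi-\theta\}.
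\end{equation}
For fixed $x_k$ and $z_l$, the velocities $\xi_k$ in $\mathcal R$ fill a disc of radius $2\theta$ and a cone of aperture $2\theta$ whose vertex has norm at most $Cm_l$. In polar coordinates about the vertex, we see that the integral of $\langle\xi_k\rangle^{-3}$ over this set is at most $C\theta m_l$. As $m_k^nf\leq C_n\langle\xi_k\rangle^{-3}$, we get, for $u\geq0$,
\begin{equation}\label{res}
\E_t\big[m^n\one_{\mathcal R}\,u(x)\big]\leq C_n\theta\norm u_{L^1}.
\end{equation}

Set $\psi_{kl}=\psi_{lk}:=A_{kl}\cdot J(x,w)$ for solid and mixed pairs, and $\psi_{kl}:=0$ if both indices are fluid. The correctors are
\[
\Psi_1:=\UU[\psi],\qquad\Psi_2:=-\sum_{k\leq N<l}\chi(Nx_{kl})\,A_{kl}\cdot x_{kl}^\bot .
\]
Let $\phi^\flat_{kl}:=\chi(Nx_{kl})\phi_{kl}$ for mixed pairs, and $\phi^\flat_{kl}:=0$ otherwise. The measure $\mu_k(t)$ is the image of $\mu_k(0)$ by the flow of $\LL^0$, so $P_k$ commutes with $\LL^0$. Hence
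\begin{equation}\label{decomp}
U-\LL(\Psi_1+\Psi_2)=(U-\UU[\phi])+T_1-T_2+T_3,
\end{equation}
where
\[
T_1:=\UU[\phi-\phi^\flat-\LL^0\psi],\qquad T_2:=\sum_ke_k\cdot D_k\Psi_1,\qquad T_3:=\UU[\phi^\flat]-\LL\Psi_2 .
\]

\begin{claim}\label{c1}
$T_1$ is admissible.
\end{claim}

\begin{proof}
If both indices are fluid, then \eqref{A} gives $|A_{kl}|\leq Cm_{kl}^{a-1}|x_{kl}|$. So $|\phi_{kl}|\leq Cm_{kl}^{a-1}$, and Lemma \ref{tail}(2) applies. For the other pairs, \eqref{A} and \eqref{J} give
\[
\big|\LL^0\psi_{kl}-A_{kl}\cdot(w\cdot\nabla_x)J\big|\leq C\theta^{-3}m^a\one_{|x|\leq2r}.
\]
The right-hand side has $L^2$ norm at most $C\theta^{-3}r$, so its contribution is negligible by \eqref{orth}. We split $h_{kl}:=A_{kl}\cdot(K-(w\cdot\nabla_x)J)$ into $(1-\chi(Nx))h_{kl}$ and $\chi(Nx)h_{kl}$.

By \eqref{rem}, the first part satisfies the pointwise bound of Lemma \ref{tail}(2). By \eqref{res} and the inequality $Nr'\leq1/r$, its squared $L^2$ norm is at most $C\ln(2/r)+C\theta\ln N\leq CS$. Its contribution is therefore admissible.

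For a solid pair, the second part has $L^1$ norm at most $C(N^{-2}+\theta/N)$ by \eqref{rem} and \eqref{res}. Its contribution is negligible by \eqref{orth}. For a mixed pair, the second part equals $\phi^\flat_{kl}$, because $\nabla_xJ=0$ for $|x|\leq2/N<r'$. It thus cancels in $T_1$.
\end{proof}

\begin{claim}\label{c2}
$T_2$ is negligible.
\end{claim}

\begin{proof}
For any $k\neq l$, set $b_{kl}:=D_k\psi_{kl}$ and $\tilde b_{kl}:=(1-P_l)b_{kl}$, so that $T_2=\frac1N\sum_{k\neq l}e_k\cdot\tilde b_{kl}$. The derivative $\nabla_xJ$ appears in $b_{kl}$ only for mixed pairs. Hence
\[
|b_{kl}|\leq C\theta^{-3}m_{kl}^a\,\frac{\one_{|x_{kl}|\leq2r}}{|x_{kl}|+(rN)^{-1}} .
\]
In particular, since $\theta^{-3}r=\theta^2$,
\begin{equation}\label{b}
P_l|b_{kl}|\leq C\theta^2m_k^a,\quad P_k|b_{kl}|\leq C\theta^2m_l^a,\quad|b_{kl}|\leq C\theta^2Nm_{kl}^a,\quad\norm{b_{kl}}_2\leq C\theta^{-3}\sqrt{\ln N}.
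\end{equation}
Insert \eqref{ek} in $T_2$. By \eqref{b} and \eqref{split}, the term $K\ast\bar\mu_k$ contributes $O(\theta^2)$ in $L^1$, and $K''$ contributes $O(1/N)$. With $\tilde K_{kj}:=(1-P_j)K'(x_{kj})$, we are left with
\[
\frac1{N^2}\sum_{k,j,l\text{ distinct}}\tilde K_{kj}\cdot\tilde b_{kl}+\frac1{N^2}\sum_{k\neq l}\tilde K_{kl}\cdot\tilde b_{kl}=:T_{2,1}+T_{2,2}.
\]

Let $X_{kjl}:=\tilde K_{kj}\cdot\tilde b_{kl}$. This function is centred in $z_j$ and in $z_l$, and $\norm{X_{kjl}}_2\leq C\theta^{-3}\ln N$. Minkowski's inequality in $L^2(\mu_j)$ gives
\[
\norm{P_kX_{kjl}}_2\leq\norm{P_k[K'(x_{kj})\cdot b_{kl}]}_2\leq C\sqrt{\ln N}\,\norm{P_k|b_{kl}|}_2\leq C\theta^2\sqrt{\ln N}.
\]
The functions $(1-P_k)X_{kjl}$ are orthogonal for different sets $\{k,j,l\}$. For each $k$, the functions $P_kX_{kjl}$ are orthogonal for different sets $\{j,l\}$. Thus, by \eqref{param},
\[
\norm{T_{2,1}}_2\leq CN^{-1/2}\theta^{-3}\ln N+C\theta^2\sqrt{\ln N}\leq C\theta .
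\]

In $T_{2,2}$ we may replace each term by $Y_{kl}:=K'(x_{kl})\cdot b_{kl}$. This costs $O(\theta^2)$ in $L^1$, by \eqref{b} and because $P_l|K'(x_{kl})|\leq C$. Since $D_k\cdot K'(x_{kl})=0$, an integration by parts gives
\[
|\E_tY_{kl}|=\big|\E_t[\psi_{kl}\,K'(x_{kl})\cdot A_k]\big|\leq C\theta^{-2}r .
\]
The pointwise bounds on $b_{kl}$ also give
\[
\norm{P_kY_{kl}}_2+\norm{P_lY_{kl}}_2\leq C\theta^{-3}\ln N,\qquad\norm{Y_{kl}}_2\leq C\theta^2N\sqrt{\ln N}.
\]
Decompose $Y_{kl}$ into its mean, two centred functions of one variable, and $(1-P_k)(1-P_l)Y_{kl}$. By orthogonality,
\[
\Big\|\frac1{N^2}\sum_{k\neq l}Y_{kl}\Big\|_2\leq C\big(\theta^{-2}r+N^{-1/2}\theta^{-3}\ln N+\theta^2\sqrt{\ln N}\big)\leq C\theta .\qedhere
\]
\end{proof}

\begin{claim}\label{c3}
$T_3$ is admissible.
\end{claim}

\begin{proof}
For a mixed pair we have
\[
\LL x=\frac1NK(x)^\bot+w-(e_l^k)^\bot .
\]
The first term describes the rotation of the fluid point around the solid one. It is orthogonal to $x$, so it does not act on $\chi(Nx)$. Therefore
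\[
\Big|\LL\big(-\chi(Nx)x^\bot\big)-\frac1N\chi(Nx)K(x)\Big|\leq C(m+|e_l^k|)\one_{|x|\leq2/N}.
\]
By \eqref{A} we also have $|\LL A_{kl}|\leq Cm^a\big(1+\frac1{N|x|}+|e_k^l|+|e_l^k|\big)$. Hence
\[
\Big|\LL\Psi_2-\frac1N\sum_{k<l}\phi^\flat_{kl}\Big|\leq C\sum_{k<l}m_{kl}^a\big(1+|e_k^l|+|e_l^k|\big)\one_{|x_{kl}|\leq2/N}.
\]
The terms containing $e_k^l$ or $e_l^k$ have a negligible sum, by \eqref{field}. The rest is $\frac CN\sum_{k<l}h_{kl}$ with $h_{kl}:=Nm_{kl}^a\one_{|x_{kl}|\leq2/N}$. Both parts of Lemma \ref{tail} apply to $h$, so this sum is admissible. Finally $\UU[\phi^\flat]-\frac1N\sum_{k<l}\phi^\flat_{kl}$ is admissible by Lemma \ref{tail}(1).
\end{proof}

Let $\Psi:=\Psi_1+\Psi_2$. By \eqref{decomp}, Lemma \ref{Ulem} and the three claims, $U-\LL\Psi$ is admissible. It remains to make $\Psi$ bounded. We have $\norm{\Psi_1}_2\leq C\theta^{-2}r=C\theta^3$ and $\norm{\Psi_2}_1\leq C/N$, so $\PP_t(|\Psi|>1)\leq C\theta^6$. Take a smooth function $\Theta:\R\to[-2,2]$ with $0\leq\Theta'\leq1$ and $\Theta'=1$ on $[-1,1]$, and set $\Theta_S:=\Theta(\Psi)$. Then
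\[
|U-\LL\Theta_S|=\big|\Theta'(\Psi)(U-\LL\Psi)+(1-\Theta'(\Psi))U\big|\leq|U-\LL\Psi|+|U|\one_{|\Psi|>1}.
\]
The last term is negligible by Lemma \ref{Ulem}. This proves Proposition \ref{key}. \qed

\subsection{Proof of Theorem \ref{main}}

Let $Z$ solve \eqref{points} with $z_i(0)=(q_i^0,p_i^0)$ and $z_{N+j}(0)=y_j$. Let $\Omega$ be given by Theorem \ref{density}. Decreasing $c$, we may assume that $\lambda^{\kappa+1}\leq N$.

We first prove the estimates for $Z$. Let $\bar z_k$ be the solid or fluid characteristic of \eqref{kin} starting from $z_k(0)$. As $E$ is Lipschitz, Grönwall's lemma gives $\sup_t|z_k-\bar z_k|\leq C\int_0^T|e_k(t,Z(t))|\dd t$. By \eqref{dom} and \eqref{field},
\[
\E\Big[\one_\Omega\,\frac1N\sum_k\sup_{t\leq T}|z_k-\bar z_k|\Big]\leq C\lambda^\kappa\sqrt{\frac{\ln N}N}.
\]
The paths $t\mapsto\delta_{\bar z_k(t)}$ are independent elements of the Hilbert space $H^1(0,T;H^{-5})$, with mean $\mu_k$ and norm at most $C\langle z_k(0)\rangle$. Summing over either species, we thus have
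\[
\E\sup_{t\leq T}\Big\|\frac1N\sum_k\big(\delta_{\bar z_k(t)}-\mu_k(t)\big)\Big\|_{H^{-5}}^2\leq\frac CN .
\]
Since $\norm{\delta_z-\delta_{z'}}_{H^{-5}}\leq C|z-z'|$, Markov's inequality gives \eqref{conv} and \eqref{traj} for the system \eqref{points}, outside an event of probability $C/\lambda$.

Next we separate the points. Let $d:=N^{-3}$ and $M:=\sum_{k<l}\chi(x_{kl}/d)$. The contribution of the mutual interaction of $k$ and $l$ to $\LL x_{kl}$ is orthogonal to $x_{kl}$. Hence
\[
|\LL M|\leq\frac Cd\sum_{k<l}\big(m_{kl}+|e_k^l|+|e_l^k|\big)\one_{|x_{kl}|\leq2d},
\]
and $\E_0M+\E_t|\LL M|\leq CN^2d=C/N$. By \eqref{dom}, $\E[\one_\Omega\sup_tM(Z(t))]\leq C\lambda^\kappa/N\leq C/\lambda$. So, outside an event of probability $C/\lambda$,
\begin{equation}\label{sep}
|x_k(t)-x_l(t)|\geq d\qquad\text{for all }k\neq l\text{ and }t\leq T .
\end{equation}
This implies \eqref{data}. Theorem \ref{main} now follows from the next lemma. It is a quantitative form of the localization argument of Marchioro and Pulvirenti \cite{MP}, with higher moments used as in \cite{ISG}.

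\begin{lemma}
Assume \eqref{sep} and $\epsilon\leq e^{-N^7}$. Write $\omega_N=\frac1N\sum_j\nu_j$, where $\nu_j(t)$ is the image of $(\pi\epsilon^2)^{-1}\one_{B(y_j,\epsilon)}$ by the flow of $V_N$. Then, for $t\leq T$,
\[
|(q_i,p_i)(t)-z_i(t)|\leq\epsilon^{1/8},\qquad\supp\nu_j(t)\subset\overline B\big(x_{N+j}(t),\epsilon^{1/8}\big).
\]
\end{lemma}

\begin{proof}
We work on the largest interval $[0,t^*]\subset[0,T]$ on which $|q_i-x_i|\leq d/4$ and $\supp\nu_j\subset\overline B(x_{N+j},d/4)$ for all $i,j$. On this ball $V_N=\frac1N(K\ast\nu_j)^\bot+F_j$, where $F_j$ is Lipschitz with constant $L:=Cd^{-2}=CN^6$. We denote by $\Lambda$ any quantity bounded by $e^{CL}$.

The centre $c_j:=\int x\,\nu_j$ satisfies $\dot c_j=\int F_j\nu_j$. Fix $j$, take $c_j(t)$ as the origin, and set $I_n:=\int|x|^n\nu_j$. On the support of $\nu_j$ we have $|F_j(x)-\dot c_j|\leq L(|x|+I_1)$. Moreover
\begin{equation}\label{radial}
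x\cdot K(x-y)^\bot=y\cdot K(x-y)^\bot,\qquad|x\cdot K(x-y)^\bot|\leq\frac{\min(|x|,|y|)}{2\pi|x-y|}.
\end{equation}
Symmetrizing the self-interaction and using $I_1I_{n-1}\leq I_n$, we obtain
\[
\dot I_n\leq2nLI_n+\frac n{2N}\iint\big(|x|^{n-2}-|y|^{n-2}\big)\,x\cdot K(x-y)^\bot\,\nu_j(x)\nu_j(y)\dd x\dd y .
\]
Thus $\dot I_2\leq4LI_2$ and $\dot I_5\leq10LI_5+CI_1I_2$. It follows that $I_1^2\leq I_2\leq\Lambda\epsilon^2$ and $I_5\leq\Lambda\epsilon^3$.

Let $s(t)$ be the distance from $c_j$ to a fluid trajectory in $\supp\nu_j$. To bound the radial velocity, we use \eqref{radial} for the vorticity in $\{|y|\leq s/2\}$. We use \eqref{pot} for the remaining vorticity, whose mass is at most $32I_5s^{-5}$. This gives
\[
\dot s\leq L(s+I_1)+CI_1s^{-2}+C\big(\epsilon^{-2}I_5s^{-5}\big)^{1/2}.
\]
So $\dot s\leq Ls+\Lambda\epsilon^{1/7}$ whenever $s\geq\epsilon^{1/7}$, and therefore $s\leq\Lambda\epsilon^{1/7}$.

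Finally, $((q_i,p_i)_i,(c_j)_j)$ solves \eqref{points} up to an error $\Lambda\epsilon$, with initial value $Z(0)$. By Grönwall's lemma it stays within $\Lambda\epsilon$ of $Z$. For large $N$ we have $\Lambda\epsilon^{1/7}\leq\epsilon^{1/8}<d/4$. Hence $t^*=T$, and the lemma follows.
\end{proof}

\section{Mean-field limit in the monokinetic regime}\label{sec:mono}

Here the constants also depend on $\sup_N\norm{\omega_N^0}_{L^1\cap L^\infty}$. Set $u:=K\ast(\omega_N-\omega)$. This field is a gradient, belongs to $H^1$, and is bounded in $L^\infty\cap\mathcal C^{0,1/2}$ uniformly in $N$.

As in \cite{Ser,Men}, let $\rho_N^\eta$ be obtained by spreading each mass of $\rho_N$ uniformly on a circle of radius $\eta$. We take $\eta:=N^{-2}$ and set $W:=K\ast(\rho_N^\eta-\rho)$. Newton's theorem gives
\begin{equation}\label{VN}
\norm{V_N-V-(u+W)^\bot}_{L^1}\leq\norm{K\one_{B(0,\eta)}}_{L^1}=\eta .
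\end{equation}
Expand $\norm W_{L^2}^2=\iint g(x-y)(\rho_N^\eta-\rho)^{\otimes2}(\mathrm dx\dd y)$. Spreading does not increase the interaction of two distinct particles, because $g$ is superharmonic. The self-interactions add up to $\frac{\ln N}{\pi N}$. The cross term changes by $O(\eta)$, because $g\ast\rho$ is Lipschitz. We can thus fix $B$ so that
\begin{equation}\label{coer}
\norm W_{L^2}^2+\frac{\ln N}N\leq\mathcal F_N+B\frac{\ln N}N .
\end{equation}
The following lemma allows us to do without the $L^2$ norm of $\omega_N-\omega$.

\begin{lemma}\label{trace}
We have $\frac1N\sum_i|u(q_i)|^2\leq C\mathcal G_N$.
\end{lemma}

\begin{proof}
As $\nabla u$ is symmetric, $|\nabla u|^2=(\div u)^2-2\det\nabla u$. The function $|u|^2\det\nabla u$ is the Jacobian of the $H^1$ map $(u_1^3/3+u_1u_2^2,\,u_2)$, so its integral vanishes. Therefore
\[
\int|u|^2|\nabla u|^2=\int|u|^2(\omega_N-\omega)^2\leq C\norm u_{L^2}^2 .
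\]
Since $\rho_N^\eta=\rho+\div W$, we get
\[
\int|u|^2\dd\rho_N\leq C\eta^{1/2}+\int|u|^2\rho-\int W\cdot\nabla|u|^2\leq C\big(N^{-1}+\norm u_{L^2}^2+\norm W_{L^2}^2\big),
\]
and we conclude by \eqref{coer}.
\end{proof}

\subsection{Proof of Theorem \ref{monothm}}

Set
\[
w_i:=p_i-v(t,q_i),\qquad h_i:=\frac1N\sum_{j\neq i}K(q_i-q_j)-K\ast\rho(q_i).
\]
The derivative of $v$ along its own characteristics is $v^\bot+E$. This holds along almost every characteristic, and hence along all of them by continuity. Comparing $q_i$ with the characteristic through $(t,q_i(t))$, we obtain for almost every $t$
\[
\big|\dot w_i-w_i^\bot-h_i-u(q_i)\big|\leq\norm{\nabla v}_{L^\infty}|w_i| .
\]
The potential energies are differentiated by smoothing $g$, as in \cite[Section 3.2]{Men}. This gives
\begin{align}
\frac{\mathrm d\mathcal F_N}{\mathrm dt}&=-\frac2N\sum_iw_i\cdot h_i+\iint_{\Delta^c}(v(x)-v(y))\cdot\nabla g(x-y)\,(\rho_N-\rho)^{\otimes2}(\mathrm dx\dd y),\label{dF}\\
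\frac{\mathrm d}{\mathrm dt}\norm u_{L^2}^2&=-2\int u\cdot V\,(\omega_N-\omega)-2\int u\cdot(V_N-V)\,\omega_N .\label{du}
\end{align}
We use the commutator estimate of Rosenzweig and Serfaty \cite[Theorem 1.1]{RS}. For a Lipschitz field $v$ and a bounded, compactly supported probability density $\rho$ with $N\norm\rho_{L^\infty}>1$, it bounds the double integral in \eqref{dF} by
\[
C\norm{\nabla v}_{L^\infty}\Big(\mathcal F_N+\frac{\ln(N\norm\rho_{L^\infty})}{4\pi N}+\frac CN\Big).
\]
This is at most $C\mathcal G_N$. By \eqref{VN} and \eqref{coer}, the last term of \eqref{du} is also at most $C\mathcal G_N$. In the other term we use $u\div u=\div(u\otimes u)-\frac12\nabla|u|^2$ and $\div V=0$. The terms containing $h_i$ cancel in the derivative of $\mathcal G_N$, and Lemma \ref{trace} controls $\frac2N\sum_iw_i\cdot u(q_i)$. We arrive at
\begin{equation}\label{dG}
\frac{\mathrm d\mathcal G_N}{\mathrm dt}\leq C\mathcal G_N+\mathcal I,\qquad\mathcal I:=-2\int u\cdot V\,(\omega_N-\omega)=2\int\nabla V:u\otimes u .
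\end{equation}
Point (2) follows by Grönwall's lemma.

For point (1) we use Yudovich's argument \cite{Yud}. The Calderón--Zygmund inequality gives $\norm{\nabla V}_{L^p}\leq Cp$ for $p\geq2$. As $u$ is bounded, $|\mathcal I|\leq Cp\,\mathcal G_N^{1-1/p}$. Taking $p=2+\ln_+(1/\mathcal G_N)$, we obtain
\[
\frac{\mathrm d\mathcal G_N}{\mathrm dt}\leq C\mathcal G_N\big(1+\ln_+(1/\mathcal G_N)\big),
\]
which integrates to (1).

For point (3), the first expression of $\mathcal I$ gives $|\mathcal I|\leq C\mathcal G_N'$. The $L^2$ norms of $\omega$ and $\omega_N$ are conserved. The function $\omega$ is Lipschitz in $(t,x)$, so we can use it as a test function in the equation for $\omega_N$. Since $V_N-V$ is divergence-free, we find
\[
\frac{\mathrm d}{\mathrm dt}\norm{\omega_N-\omega}_{L^2}^2=-2\int(\omega_N-\omega)\,(V_N-V)\cdot\nabla\omega\leq C\mathcal G_N'
\]
by \eqref{VN} and \eqref{coer}. Adding this to \eqref{dG} and applying Grönwall's lemma proves (3). \qed

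\subsection{Proof of the estimate in Remark \ref{compare}}

In our notation, the energy of \cite{Men} is
\[
\mathcal H_N=\mathcal H_N^*-B\frac{\ln N}N+B'N^{-\gamma},\qquad\mathcal H_N^*:=\mathcal G_N'+\norm u_{L^2}^2+2\int g\ast(\omega_N-\omega)\dd(\rho_N-\rho),
\]
with $B'>0$ and $0<\gamma<1$. The last term equals $2\int u\cdot W+O(\eta)$, so its absolute value is at most $\frac32\norm u_{L^2}^2+\frac23\norm W_{L^2}^2+C\eta$. By \eqref{coer}, we have $\frac14\mathcal G_N'\leq\mathcal H_N^*\leq C\mathcal G_N'$ for large $N$. Point (3) thus gives $\mathcal H_N^*(t)\leq C\mathcal H_N^*(0)$ with $C\geq1$, and hence
\[
\mathcal H_N(t)\leq C\Big(\mathcal H_N(0)+\frac{\ln N}N\Big).
\]

\end{document}
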